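# Negative energy blowup for the Hartree hierarchy and the Hartree equation without symmetry or decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that negative energy forces finite-time blowup for the focusing Hartree hierarchy and the Hartree equation, with no radial symmetry and no spatial moment. The potential may have any singularity $|x|^{-\alpha}$ with $2\le\alpha<\min(d,4)$. The method also rules out infinite-time grow-up below the ground state mass–energy level for the power NLS in the whole range $0<s_c<1$.

## 1. Introduction

Let $d\ge3$ and $2\le\alpha<\min(d,4)$. Let $V\in C^1(\mathbb R^d\setminus\{0\})$ be real and even, with

$$|V(x)|+|x||\nabla V(x)|\le C|x|^{-\alpha}.$$

If $\alpha>2$, assume also that $\nabla(V-|x|^{-\alpha})=o(|x|^{-\alpha-1})$ as $x\to0$. These are standing assumptions. The usual blowup condition is

$$V+\tfrac12x\cdot\nabla V\le0.\tag{1}$$

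Examples are $|x|^{-\alpha}$ and $e^{-|x|}|x|^{-\alpha}$. We study the hierarchy

$$i\partial_t\gamma^{(k)}+\sum_{l=1}^k(\Delta_{x_l}-\Delta_{x_l'})\gamma^{(k)}=-\sum_{l=1}^k\int\big(V(x_l-y)-V(x_l'-y)\big)\gamma^{(k+1)}(\mathbf x,y,\mathbf x',y)\,dy\tag{2}$$

and the equation

$$i\partial_tu+\Delta u+(V*|u|^2)u=0.\tag{3}$$

Put $\rho=|u|^2$, $M=\int\rho$, $K=\int|\nabla u|^2$ and $z=x-y$, and write $\rho\rho$ for $\rho(x)\rho(y)\,dx\,dy$. The energy and the virial functional are

$$E=\tfrac12K-\tfrac14\iint V(z)\rho\rho,\qquad \mathcal V=4K+\iint z\cdot\nabla V(z)\rho\rho=8E+\iint(2V+z\cdot\nabla V)\rho\rho .$$

Thus (1) gives $\mathcal V\le8E$.

### Previous results

Bulut [B], following Chen–Pavlović–Tzirakis [CPT], proved negative energy blowup for (2) under (1), for data that have finite variance or are radial. Those theorems are stated for Schwartz potentials. But (1) says that $r^2V(re)$ is nonincreasing in $r$ for each unit vector $e$, so the only such Schwartz potential is $0$. A singularity of order at least $|x|^{-2}$ is necessary, which explains our assumptions.

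For (3), blowup is known for finite variance by Glassey's argument [G], and for radial data by Hirata [H], following Ogawa–Tsutsumi [OT1]. For general data, the available results give only blowup or infinite-time growth; see [CG].

For the power NLS

$$i\partial_tu+\Delta u+|u|^{p-1}u=0,\qquad s_c=\tfrac d2-\tfrac2{p-1},\tag{4}$$

the same alternative is proved in [HR, DWZ]. Holmer and Roudenko [HR] conjectured, for the 3D cubic equation, that blowup always occurs in finite time. Yang [Y] recently proved this, and the preprint [P1] treats $0<s_c\le\frac12$. For $s_c=0$, negative energy blowup without symmetry or decay is known for $d=1$ [OT2] and for mass close to that of the ground state [MR]. For (3) the corresponding exponent is $s_c=(\alpha-2)/2$.

### New results

An *admissible solution* of (2) on an interval $I\ni0$ is a family of nonnegative trace-one operators $\gamma^{(k)}(t)$ on $L^2_{\rm sym}(\mathbb R^{dk})$ such that:

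- $\operatorname{Tr}_{k+1}\gamma^{(k+1)}=\gamma^{(k)}$;
- for each $k$, $\operatorname{Tr}\big(\prod_{l\le k}(1-\Delta_{x_l})\gamma^{(k)}(t)\big)$ is locally bounded in $t$, with no restriction on its growth in $k$;
- the time-integrated form of (2) holds when tested against tensor products of Schwartz functions.

Its energy is $E_\gamma=\frac12\operatorname{Tr}(-\Delta\gamma^{(1)}(0))-\frac14\operatorname{Tr}(V(x_1-x_2)\gamma^{(2)}(0))$.

**Theorem 1.** Assume (1). If an admissible solution of (2) on $I$ has $E_\gamma<0$, then $I$ is bounded. If $\alpha>2$, then $|I|\le C(d,V,E_\gamma)$.

**Theorem 2.** Let $u\in C(I;H^1)$ solve (3).

(a) If $\alpha=2$, (1) holds and $E<0$, then $I$ is bounded.

(b) If $\alpha>2$, $M\le M_0$, $E\le E_0$ and $\mathcal V(u(t))\le-\mathcal V_0<0$ on $I$, then $|I|\le C(d,V,M_0,E_0,\mathcal V_0)$. Under (1), this applies whenever $E<0$.

For (4), put $P=\int|u|^{p+1}$, $c_p=\frac{2(p-1)}{p+1}$, $E=\frac K2-\frac P{p+1}$ and $\mathcal V=4K-dc_pP$.

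**Theorem 3.** Theorem 2(b) holds for (4) for every $d\ge1$ and $0<s_c<1$, with a constant depending on $p$ instead of $V$.

Theorems 2(b) and 3 prove the analogue of the Holmer–Roudenko conjecture for all $0<s_c<1$, both for (4) and for (3) with $V=|x|^{-\alpha}$. Indeed, let $Q$ be a ground state and $a=(1-s_c)/s_c$. Suppose that initially $M^aE<(M^aE)(Q)$ and $M^aK>(M^aK)(Q)$. The sharp Gagliardo–Nirenberg inequality and continuity preserve the second inequality. Since $\mathcal V=c_1E-c_2K$ with $c_1,c_2>0$, and $\mathcal V(Q)=0$, we get $\sup_t\mathcal V<0$.

To my knowledge, Theorems 1 and 2 are new for every $\alpha$, and Theorem 3 is new for $\frac12<s_c<1$. The energy-critical endpoint is not treated.

### Method and credit

The scheme of a bounded, density-dependent virial multiplier followed by a Riccati inequality is Yang's. For $0<s_c\le\frac12$ we use Yang's multiplier, recalled in Section 3.

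For $s_c>\frac12$, mass can concentrate along arbitrarily long curves, and no bounded vector field has derivative close to $\mathrm{Id}$ along them. Section 4, our main construction, gives a field whose derivative differs from $\mathrm{Id}$ at concentration points essentially in one direction only. It was motivated by rank restrictions for divergence-free measures [DR], and it uses random dyadic grids as in [NTV].

For $\alpha=2$ we add an interaction Morawetz term [CKSTT], localized to the exterior region, to the bootstrap of [OT2]. An exterior interaction estimate is used for scattering in [P2]. The passage to the hierarchy follows the transport approach of [ALR].

## 2. Preliminaries

We use the standard local $H^1$ theory and the conservation of $M$ and $E$ [C, Chapter 4]. Set

$$j=2\operatorname{Im}(\bar u\nabla u),\qquad v=j/\rho,\qquad w=\nabla\rho/\rho,\qquad A=4\operatorname{Re}(\nabla u\otimes\nabla\bar u).$$

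Write $\|\cdot\|$ for the $L^2(\rho\,dx)$ norm. Matrices carry the operator norm. We have $\partial_t\rho+\operatorname{div}j=0$, $A\ge\rho\,v\otimes v$, $\int\operatorname{tr}A=4K$, and $\|v\|^2,\|w\|^2\le4K$.

For a compact interval $J$ and a vector field $X\in\operatorname{Lip}(J;W^{2,\infty})$, the localized virial identity reads, for a.e. $t$,

$$\frac d{dt}\int X\cdot j=\mathcal L_X+\iint(X(x)-X(y))\cdot\nabla V(z)\rho\rho,\tag{5}$$

$$\mathcal L_X:=\int\big(\partial_tX\cdot j+DX:A+\nabla\operatorname{div}X\cdot\nabla\rho\big).$$

For (4), the last term of (5) is $-c_p\int(\operatorname{div}X)|u|^{p+1}$. As usual, (5) follows by mollifying $u$. The nonlinear term converges because $\nabla u$ lies locally in the Strichartz spaces.

Let $m(x,r)=\int_{B(x,r)}\rho$ and $\mathcal Mg(x)=\sup_r m(x,r)^{-1}\int_{B(x,r)}|g|\rho$. By the Besicovitch covering theorem, $\|\mathcal Mg\|\le C_d\|g\|$. For every nonnegative radially nonincreasing $k$,

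$$k*(|g|\rho)\le(k*\rho)\,\mathcal Mg.\tag{6}$$

Since $\partial_r(r^{-d}m(x,r))=r^{-d-1}\int_{B(x,r)}(y-x)\cdot\nabla\rho(y)\,dy$, Gronwall's lemma gives

$$m(x,r)\le e\,(r/R)^dm(x,R)\qquad\text{for }0<r\le R\le1/\mathcal Mw(x).\tag{7}$$

## 3. An adapted vector field

**Proposition 4.** Let $0<s<\min(d,2)$. Put $\nu=0$ if $s\le1$ and $\nu=1$ if $s>1$. Given $M_0,\eta,\ell_1>0$ and $0<\varepsilon<1$, there is $C_*$ with the following property.

Let $u\in C(J;H^1)$ be a nonzero solution on a compact interval with $M\le M_0$, and let $0<\ell_0<\ell_1$. Call $(x,r)$ *dense* at a given time if $r\ge\ell_0$ and $m(x,r)\ge\eta r^s$. Then there are $X\in\operatorname{Lip}(J;W^{2,\infty})$ and a symmetric matrix field $0\le\Gamma\le2\,\mathrm{Id}$ such that:

(i) $|X|\le C_*$ and $|DX-\mathrm{Id}+\Gamma|\le\varepsilon$;

(ii) $\mathcal L_X\le(4+\varepsilon)K$ for a.e. $t$;

(iii) if $(x,r)$ is dense, then $|\Gamma-\Gamma(x)|\le\varepsilon$ on $B(x,r)$, and $\operatorname{tr}\Gamma(x)\le\varepsilon+\nu1_{r<\ell_1}$.

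It is essential that $C_*$ is independent of $u$, $J$ and $\ell_0$. It suffices to prove the proposition with $C_d\varepsilon$ in place of $\varepsilon$.

**Proof for $s\le1$, following [Y].** Fix a coordinate $x_i$. Let $\mu$ and $\mathsf j$ be the $x_i$-marginals of $\rho$ and $j_i$, convolved with a normalized Gaussian $\varphi_\ell$ of width $\ell\le\ell_0$. Then $\mu$ is smooth, positive and vanishes at infinity, and $\int\mu'^2/\mu\le4K$. The function $F(\xi)=\int_{-\infty}^\xi\mu$ satisfies $\partial_tF=-\mathsf j\in C(J;L^2)$. Put

$$\mu^*(\xi)=\sup_{r>0,\ \pm}\frac2{r^2}\int_0^r(r-y)\mu(\xi\pm y)\,dy\ \ge\ \mu(\xi).$$

For $\kappa>0$ let $g(\xi)=\xi^2/2-\kappa^{-1}\int_0^\xi F$, and let $g-D$ be its greatest convex minorant. By Taylor's formula, the tangent to $g$ at $\xi$ lies below $g$ exactly when $\mu^*(\xi)\le\kappa$. So $\{D>0\}$ is the bounded open set $\{\mu^*>\kappa\}$. The minorant is $C^{1,1}$ and is affine on each component of this set.

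Hence $Y_\kappa=F/\kappa+D'$ has derivative $1$ on $\{\mu^*>\kappa\}$, and derivative $\mu/\kappa$ a.e. elsewhere. In particular $0\le Y_\kappa'\le1$ and $0\le Y_\kappa\le M_0/\kappa$. Marking a second time with a tilde, we have

$$\int(Y_\kappa-\tilde Y_\kappa)(D-\tilde D)'=-\int D(1-\tilde Y_\kappa')-\int\tilde D(1-Y_\kappa')\le0 .$$

Thus $\kappa\int(Y_\kappa-\tilde Y_\kappa)^2\le\int(Y_\kappa-\tilde Y_\kappa)(F-\tilde F)$. It follows that $Y_\kappa$ is Lipschitz in time for the $L^2$ distance, and $\int\mathsf j\,\partial_tY_\kappa\le0$.

Let $Y=L^{-1}\int_{\kappa_0}^{\kappa_1}Y_\kappa\,d\kappa/\kappa$, where $L=\log(\kappa_1/\kappa_0)$. With $\tau=\min(\kappa_1,\max(\mu^*,\kappa_0))$,

$$LY'=\log(\tau/\kappa_0)+\mu(\tau^{-1}-\kappa_1^{-1}),\qquad L|Y''|\le|(\log\mu^*)'|+|(\log\mu)'|.$$

The logarithmic derivative of each average defining $\mu^*$ is bounded by the uncentered $\mu$-maximal function of $\mu'/\mu$. The same therefore holds a.e. for $\mu^*$. On the line this maximal operator is bounded on $L^2(\mu)$ with an absolute constant. So $\int|Y''\mu'|\le CK/L$.

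Set $X_i=(\varphi_\ell*Y)(x_i)$ and $\Gamma=\mathrm{Id}-DX$. Then (i) holds, and (ii) holds for large $L$.

A dense pair has $r\le(M_0/\eta)^{1/s}$, so $m(x,r)\ge\eta'r$ with $\eta'=\eta'(\eta,M_0,s)$. Hence $\mu^*\ge c\eta'$ on $[x_i-2r,x_i+2r]$. Taking $\kappa_1<c\eta'$ makes $Y'=1$ there, and (iii) follows for $\ell/\ell_0$ small. ∎

## 4. Proof of Proposition 4 for $1<s<2$

### 4.1 Concentration radii

For $\sigma\in\{s,\frac12\}$ and $\kappa>0$ define

$$R_{\sigma,\kappa}(x)=\inf\Big\{R>0:\int(R+|x-y|)^{-\sigma}\rho(y)\,dy\le\kappa\Big\}.$$

This function is $1$-Lipschitz by the triangle inequality. It is nonincreasing in $\kappa$ and at most $(M_0/\kappa)^{1/\sigma}$.

**Lemma 5.** (a) Given $\sigma'\le\sigma$, $\kappa'>0$ and $\Lambda\ge1$, we have $R_{\sigma',\kappa'}\le\Lambda^{-2}R_{\sigma,\kappa}$ whenever $\kappa$ is small in terms of these parameters and $M_0$.

(b) There is $C_0=C_0(d,s)$ such that $\int|x-y|^{-\sigma}\rho(y)\,dy>C_0\kappa$ implies $R_{\sigma,\kappa}(x)\ge1/\mathcal Mw(x)$.

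*Proof.* Part (a) follows from Hölder's inequality:

$$\int(\Lambda^{-2}R+|z|)^{-\sigma'}\rho\le\Lambda^{2\sigma'}M_0^{1-\sigma'/\sigma}\Big(\int(R+|z|)^{-\sigma}\rho\Big)^{\sigma'/\sigma}.$$

For (b), suppose $R_{\sigma,\kappa}(x)<R<1/\mathcal Mw(x)$. Then $R^{-\sigma}m(x,R)$ and $\int_{|z|\ge R}|z|^{-\sigma}\rho$ are at most $2^\sigma\kappa$. By (7) and $\sigma<d$, also $\int_{|z|<R}|z|^{-\sigma}\rho\le C\kappa$. ∎

### 4.2 One block

Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,\frac12]$, $\chi=0$ on $[2,\infty)$ and $\int_0^\infty\chi=1$. For small $\delta>0$ let $\chi_\delta=\chi-\chi(\cdot/\delta)$. For a positive definite matrix $G$ and $\kappa,\ell>0$, set

$$k_\psi(z)=\kappa^{-1}(\psi+z\cdot Gz)^{-\sigma/2},\qquad f(x,\psi)=k_\psi*\rho(x),\qquad\theta(x)=\int_0^{f(x,\ell^2)}\chi\in[0,1],$$

$$Z=-\frac12\int_{\ell^2}^\infty\chi_\delta(f)\nabla f\,d\psi,\qquad H=-\frac12\int_{\ell^2}^\infty D\big(\chi(f)\nabla f\big)\,d\psi .$$

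**Lemma 6.** We have $H=\theta G-\Pi$, where $\Pi\ge0$ and $\operatorname{tr}(G^{-1}\Pi)\le\sigma\theta$. Also $|DZ-H|\le\delta|G|$.

*Proof.* Let $\Theta=\frac\sigma\kappa\int(\psi+z\cdot Gz)^{-\sigma/2-1}Gz\otimes Gz\,\rho(y)\,dy$. Differentiation and Cauchy–Schwarz give

$$-\tfrac12D^2f=-(\partial_\psi f)G+\partial_\psi\Theta,\qquad\tfrac12\nabla f\otimes\nabla f\le|\partial_\psi f|\Theta,\qquad\operatorname{tr}(G^{-1}\Theta)\le\sigma f .$$

Integrating by parts in $\psi$ gives $H=\theta G-\Pi$ with

$$\Pi=\chi(f)\Theta\big|_{\psi=\ell^2}+\int_{\ell^2}^\infty|\chi'(f)|\big(|\partial_\psi f|\Theta-\tfrac12\nabla f\otimes\nabla f\big)d\psi\ge0 .$$

With $b=f(x,\ell^2)$,

$$\operatorname{tr}(G^{-1}\Pi)\le\sigma\Big(b\chi(b)+\int_0^b\xi|\chi'(\xi)|\,d\xi\Big)=\sigma\theta.$$

In particular $0\le\Pi\le\sigma\theta G$, so $|H|\le\theta|G|$. The same calculation with $\chi(\cdot/\delta)$, whose integral is $\delta$, bounds $H-DZ$. ∎

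Now let $G$ range over a compact set $\mathcal G$ of positive definite matrices. Constants $C$ may depend on $d,s,\mathcal G,\delta$, but not on $\kappa,\ell,\rho$.

The quantity $\kappa f$ is comparable to $\int(\sqrt\psi+|z|)^{-\sigma}\rho$. So for a large constant $C_1$, the radii $r^-=R_{\sigma,C_1\kappa}\le r^+=R_{\sigma,\kappa/C_1}$ satisfy

$$f\le2\ \Rightarrow\ \sqrt\psi\ge r^-,\qquad f\ge\delta/2\ \Rightarrow\ r^+\ge\max(\sqrt\psi,\,1/\mathcal Mw).\tag{8}$$

Here we used Lemma 5(b). With $\lambda=\max(r^-,\ell)$, we claim

$$\begin{gathered}|Z|\le Cr^+,\qquad|DZ|\le C,\qquad|D^2Z|\le C\min(\lambda^{-1},\mathcal Mw),\\ |D^iH|\le C\lambda^{-i}\quad(i=0,1,2),\qquad|\partial_tH|\le C\lambda^{-1}\mathcal Mv .\end{gathered}\tag{9}$$

The same bounds hold for the derivatives of $Z$ and $H$ in $G$.

To see this, put $\langle z\rangle=(\psi+|z|^2)^{1/2}$ and $f_i=(\langle\cdot\rangle^{-i}k_\psi)*\rho$. Then $f_{i+1}\le\psi^{-1/2}f_i$, and $f_if_{i'}\le ff_{i+i'}$ by Hölder. Since $f_2\le C|\partial_\psi f|$ and $f$ is monotone in $\psi$,

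$$\int_{\{f\le2\}}f_2\,d\psi\le C.\tag{10}$$

By (6) and the continuity equation,

$$|\partial^\beta f|\le Cf_{|\beta|},\qquad|\nabla\partial^\beta f|\le Cf_{|\beta|}\mathcal Mw,\qquad|\partial_t\partial^\beta f|\le C\psi^{-1/2}f_{|\beta|}\mathcal Mv .$$

In the middle estimate one derivative falls on $\rho$. All three persist after differentiating in $G$.

Thus the $i$-th spatial derivatives of $\chi(f)\nabla f$ and $\chi_\delta(f)\nabla f$ are bounded by $Cf_{i+1}1_{f\le2}$. One more spatial derivative costs a factor $\min(\psi^{-1/2},\mathcal Mw)$, and a time derivative costs $\psi^{-1/2}\mathcal Mv$. Now (8) and (10) give (9). For $Z$ itself, integrate $f_1\le2\psi^{-1/2}$ over $\psi\le(r^+)^2$.

Finally, for fixed $G$,

$$DZ(x)=\int\mathcal K(x,y)\rho(y)\,dy,\qquad\partial_tZ(x)=-\int\mathcal K(x,y)v(y)\rho(y)\,dy,\tag{11}$$

where

$$\mathcal K(x,y)=-\frac12\int_{\ell^2}^\infty\big[\chi_\delta(f)D^2k_\psi(z)+\chi_\delta'(f)\nabla f\otimes\nabla k_\psi(z)\big]d\psi.$$

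We have $|\mathcal K|\le C\mathcal K^*$, with

$$\mathcal K^*(x,y)=\int_{\{\psi\ge\ell^2,\ \delta/2\le f\le2\}}\big(\langle z\rangle^{-2}+f_1\langle z\rangle^{-1}\big)k_\psi(z)\,d\psi .$$

By (6), (8) and (10),

$$\int\mathcal K^*|g|\rho\,dy\le C\mathcal Mg(x),\qquad\int|z|\,\mathcal K^*|g|\rho\,dy\le Cr^+(x)\mathcal Mg(x).\tag{12}$$

### 4.3 Choosing the matrices

We shall add $2N$ blocks, with exponents $\sigma_n=s$ for $n\le N$ and $\sigma_n=\frac12$ for $n>N$. This subsection is linear algebra. At step $n$ we choose $c_n\in[0,1]$ and $G_n>0$ in terms of $H_1,\dots,H_{n-1}$. We then receive an arbitrary $H_n=\theta_nG_n-\Pi_n$ as in Lemma 6, and set

$$\Gamma_0=\mathrm{Id},\qquad\Gamma_n=\Gamma_{n-1}-hc_nH_n .$$

**Lemma 7.** There are $T$ and $\mathcal G$, depending only on $d,s,\varepsilon$, such that for all large $N$ and $h=T/N$ the following holds. One can choose $(c_n,G_n)\in[0,1]\times\mathcal G$ as smooth functions of $H_1,\dots,H_{n-1}$ so that:

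- $0\le\Gamma_n\le2\,\mathrm{Id}$ for all $n$;
- $\operatorname{tr}\Gamma_{2N}\le1+4d\varepsilon$ if $\theta_n=1$ for all $n\le N$;
- $\operatorname{tr}\Gamma_{2N}\le2d\varepsilon$ if $\theta_n=1$ for all $n>N$.

*Proof.* Let $s'=(s+2)/2$. Choose an integer $q\ge2$ with $(d+1)^{1/q}\le1+\varepsilon$ and $2^{q+1}/(1+2^q)\ge s'$. Choose $T$ with $qT(s'-s)\varepsilon\ge d+1$ and $e^{-T/2}\le\varepsilon$. For a positive definite $S$ put

$$G(S)=S(\varepsilon^q+S^q)^{-1},\qquad\tau(S)=\operatorname{tr}\big(S^{q-1}G(S)\big).$$

Let $\zeta(S)\in[0,1]$ be a smooth function of $\tau(S)$, equal to $0$ for $\tau\le s$ and to $1$ for $\tau\ge s'$. Starting from $S_0=\mathrm{Id}$, define for $1\le n\le N$

$$G_n=G(S_{n-1}),\qquad S_n=S_{n-1}-h\zeta(S_{n-1})H_n,\qquad c_n=(1-n/N)\zeta(S_{n-1}).$$

Since $H_n\le G_n\le\varepsilon^{-q}S_{n-1}$, we have $S_n\ge(1-h\varepsilon^{-q})S_{n-1}$. So $S_n\ge\exp(-2T\varepsilon^{-q})\,\mathrm{Id}$ for large $N$.

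Since $S^{q-1}\le G(S)^{-1}$, Lemma 6 gives $\operatorname{tr}(S_{n-1}^{q-1}H_n)\ge\theta_n(\tau(S_{n-1})-s)$. As long as $S_{n-1}\le2\,\mathrm{Id}$, Taylor's formula therefore yields

$$\operatorname{tr}S_n^q\le\operatorname{tr}S_{n-1}^q-qh\theta_n(s'-s)1_{\{\tau(S_{n-1})\ge s'\}}+C(d,q,\varepsilon)h^2.\tag{13}$$

For large $N$, induction gives $\operatorname{tr}S_n^q\le d+1$, and hence $S_n\le(1+\varepsilon)\mathrm{Id}$.

The choice of $c_n$ gives $\Gamma_n=\frac1N\sum_{i=0}^{N-1}S_{\min(i,n)}$ for $n\le N$. So $\Gamma_n$ obeys the same upper and lower bounds.

Suppose $\theta_1=\dots=\theta_N=1$. By (13), at most $\varepsilon N$ indices $i<N$ have $\tau(S_i)\ge s'$. For every other index, the choice of $q$ forces the second largest eigenvalue of $S_i$ to be below $2\varepsilon$. Hence $\operatorname{tr}\Gamma_N\le1+4d\varepsilon$.

For $n>N$ take $c_n=1$ and $G_n=\Gamma_{n-1}$. Now $\Pi_n\le\frac12\theta_nG_n$, so

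$$(1-h)\Gamma_{n-1}\le\Gamma_n\le(1-h\theta_n/2)\Gamma_{n-1}.$$

This gives the remaining claims, and all $G_n$ lie in a compact set independent of $N$. ∎

### 4.4 The field

Fix $\delta$ with $2T\delta\sup_{\mathcal G}|G|\le\varepsilon$. We shall take $N$ large, and then $\Lambda$ large depending on $N$. Below, $C$ is independent of $N$ and $\Lambda$, and $C_N$ is independent of $\Lambda$.

Block $n$ has parameters $\sigma_n,\kappa_n,\ell(n)$ and radii $r_n^\pm$. We take $\ell(n)=\ell_0$ for $n\le N$ and $\ell(n)=\ell_1$ for $n>N$. The index $n=0$ is used only for its radii. Choose $\kappa_{2N},\kappa_{2N-1},\dots,\kappa_0$ successively so small that

$$r_n^+\le\Lambda^{-2}r_{n-1}^-,\tag{14}$$

$$r_n^-(x)>\Lambda r\quad\text{if $(x,r)$ is dense and either $n\le N$ or $r\ge\ell_1/\Lambda$.}\tag{15}$$

Lemma 5(a) gives (14). For (15), use that a dense pair has $\int(\Lambda r+|z|)^{-\sigma_n}\rho\ge(\Lambda+1)^{-\sigma_n}\eta r^{s-\sigma_n}$. The $\kappa_n$ do not depend on $u$, $J$ or $\ell_0$.

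Run Lemma 7 at each point $(t,x)$, with $H_n$ the matrix $H$ of block $n$ evaluated at $G=G_n(t,x)$. Define

$$X=h\sum_{n=1}^{2N}c_nZ_n(\,\cdot\,;G_n),\qquad\Gamma=\Gamma_{2N}.$$

Since $\psi\ge\ell_0^2$, we have $X\in\operatorname{Lip}(J;W^{2,\infty})$. Below, derivatives of $Z_n$ are taken with $G$ frozen.

Let $\lambda_n=\min_{1\le i\le n}\max(r_i^-,\ell(i))\ge r_n^-$. By (9), the chain rule and induction, each $F\in\{H_n,\Gamma_n,c_{n+1},G_{n+1}\}$ satisfies

$$|D^iF|\le C_N\lambda_n^{-i}\quad(i=1,2),\qquad|\partial_tF|\le C_N\lambda_n^{-1}\mathcal Mv.\tag{16}$$

Call block $n$ *active* at a point if its function $f$ satisfies $f(x,\ell(n)^2)\ge\delta/2$ there. An inactive block vanishes near that point. An active block has $1/r_n^+\le\mathcal Mw$, by (8).

**Proof of (i).** By (9), $|X|\le C\sup r_1^+\le C_*$. By (9), (14) and (16), the terms of $DX$ in which $c_n$ or $G_n$ is differentiated total at most $C_N\Lambda^{-2}$. Lemma 6 then gives $|DX-\mathrm{Id}+\Gamma|\le\varepsilon+C_N\Lambda^{-2}$.

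**Proof of (iii).** Let $(x,r)$ be dense. By (15) and the Lipschitz property of the radii, $\lambda_{2N}\ge(\Lambda-1)r$ on $B(x,r)$. When $r<\ell_1/\Lambda$, use here that $\ell(n)=\ell_1$ for $n>N$. So $\Gamma$ oscillates by at most $C_N/\Lambda$ on this ball.

By (8) and (15), $\theta_n(x)=1$ for $n\le N$, and for all $n$ if $r\ge\ell_1$. Lemma 7 gives the trace bounds.

### 4.5 Proof of (ii)

**Second derivatives.** At a given point, the terms of $D^2X$ in which $c_n$ or $G_n$ is differentiated total at most

$$C_N\sum_{n\text{ active}}1/r_{n-1}^-\le C_N\Lambda^{-2}\mathcal Mw.$$

Let $n_*$ be the largest active index. For $n<n_*$ we have $|D^2Z_n|\le C/r_n^-\le C\Lambda^{-2}\mathcal Mw$, while $|D^2Z_{n_*}|\le C\mathcal Mw$. Hence $|D^2X|\le(Ch+C_N\Lambda^{-2})\mathcal Mw$, and

$$\Big|\int\nabla\operatorname{div}X\cdot\nabla\rho\Big|\le(Ch+C_N\Lambda^{-2})K.\tag{17}$$

**The time derivative.** Fix $t$. Translate the dyadic grid by a uniformly random vector in $[0,2^L)^d$, where $L$ is an integer with $2^L>\sup r_0^-$. Let $\mathbb E$ denote the average over this translation.

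Let $\mathcal P_n$ consist of the maximal cubes $Q$ with $\operatorname{diam}Q\le\Lambda^{-1}\inf_Qr_n^-$, together with the points of $\{r_n^-=0\}$. These partitions become finer as $n$ increases. Let $E_n$ be the associated conditional expectation for $\rho\,dx$. It averages over the cubes and is the identity on $\{r_n^-=0\}$. Put $v_n=E_nv$. By orthogonality of martingale differences,

$$h\sum_n\|v_n-v_{n-1}\|\le h\sqrt{2N}\,\|v\|\le CN^{-1/2}\|v\|.\tag{18}$$

Define $e_n(x)=\int\mathcal K_n(x,y)\big(v(y)-v_{n-1}(x)\big)\rho(y)\,dy$. Then (11) reads $\partial_tZ_n=-DZ_n\,v_{n-1}-e_n$. We claim that

$$\mathbb E\int|e_n||v|\rho\le C\|v\|\,\mathbb E\|v_n-v_{n-1}\|+C\Lambda^{-1/2}\|v\|^2.\tag{19}$$

Only points $x$ at which block $n$ is active matter. For such $x$, let $Q\in\mathcal P_{n-1}$ be the cube containing $x$. We split $e_n(x)$ into three parts.

*The part $y\notin Q$.* The cube $Q$ contains every dyadic cube that contains $x$ and has diameter at most $r_{n-1}^-(x)/(2\Lambda)$. So the probability that $y\notin Q$ is at most $C\Lambda|z|/r_{n-1}^-(x)$. By (12) and (14),

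$$\mathbb E\int_{Q^c}|\mathcal K_n||g|\rho\,dy\le C\Lambda^{-1}\mathcal Mg(x)$$

for every nonrandom $g$. Taking $g=v$ handles the term with $v(y)$. Taking $g=1$ shows that $b(x)=\int_{Q^c}|\mathcal K_n|\rho\,dy$, which is at most $C$, has $\mathbb Eb^2\le C/\Lambda$. Cauchy–Schwarz gives $\mathbb E\int b|v_{n-1}||v|\rho\le C\Lambda^{-1/2}\|v\|^2$.

For $y\in Q$, write $v(y)-v_{n-1}(x)=(v_n-v_{n-1})(y)+(v-v_n)(y)$.

*The part with $v_n-v_{n-1}$.* By (12), this is at most $C\mathcal M(v_n-v_{n-1})(x)$.

*The part with $v-v_n$.* This equals $\int_Q\big(\mathcal K_n(x,\cdot)-E_n\mathcal K_n(x,\cdot)\big)v\rho$. The cell of $\mathcal P_n$ containing $y$ has diameter at most $(r_n^-(x)+|z|)/\Lambda$. By (8), this is at most $2\langle z\rangle/\Lambda$ for each $\psi$ that contributes to $\mathcal K_n$. A $y$-derivative of the integrand defining $\mathcal K_n$ costs $C/\langle z\rangle$. So the oscillation of $\mathcal K_n(x,\cdot)$ on that cell is at most $C\Lambda^{-1}\mathcal K_n^*(x,y)$. This part is therefore at most $C\Lambda^{-1}\mathcal Mv(x)$.

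The maximal inequality now gives (19).

By (9), (14) and (16), the time derivatives of $c_n$ and $G_n$ contribute at most $C_N\Lambda^{-2}\mathcal Mv$ to $\partial_tX$. Using (18), (19), Lemma 6 and the choice of $\delta$, we obtain

$$\int\partial_tX\cdot j\le\mathbb E\sum_n\int(\Gamma_n-\Gamma_{n-1})v_{n-1}\cdot v\,\rho+\big(\varepsilon+CN^{-1/2}+C_N\Lambda^{-1/2}\big)\|v\|^2 .$$

We make three replacements in the sum.

1. Replace $v_{n-1}$ by $v_n$. Since $|\Gamma_n-\Gamma_{n-1}|\le Ch$, this costs $CN^{-1/2}\|v\|^2$, by (18).
2. Replace each $\Gamma_n$ by $\bar\Gamma_n=E_n\Gamma_n\ge0$. By (16), this costs $C_N\Lambda^{-1}\|v\|^2$.
3. Replace $v$ by $v_n$. This costs nothing, since $E_n$ fixes the other factors.

Conditional Jensen gives $\int\bar\Gamma_{n-1}v_n\cdot v_n\,\rho\ge\int\bar\Gamma_{n-1}v_{n-1}\cdot v_{n-1}\,\rho$. The sum is thus bounded by a telescoping one:

$$\sum_n\int(\bar\Gamma_n-\bar\Gamma_{n-1})v_n\cdot v_n\,\rho\le\int\bar\Gamma_{2N}v_{2N}\cdot v_{2N}\,\rho\le\int\bar\Gamma_{2N}v\cdot v\,\rho .$$

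Take $N$ large and then $\Lambda$ large. Since $\Gamma\ge0$ and $A\ge\rho\,v\otimes v$,

$$\int\partial_tX\cdot j\le\int\Gamma v\cdot v\,\rho+2\varepsilon\|v\|^2\le\int\Gamma:A+8\varepsilon K .$$

By (i), $\int DX:A\le4K-\int\Gamma:A+8\varepsilon K$. Adding these two bounds and (17) proves (ii), and Proposition 4. ∎

## 5. Proofs of Theorems 2(b) and 3

### The Hartree equation

Take $s=\alpha-2$, and note that $s>\nu$. Let $P=\iint|z|^{-\alpha}\rho\rho$, and let $P_\ell$ be the part of this integral where $|z|<\ell$. For $\alpha<\alpha'<\min(d,4)$, the Hardy–Littlewood–Sobolev and Sobolev inequalities give $P_\ell\le C\ell^{\alpha'-\alpha}(M+K)^2$.

Let $d\pi=r^{-\alpha-1}m(x,r)\rho(x)\,dx\,dr$. This measure has total mass $P/\alpha$. We claim that for $\eta=\eta(\varepsilon)$ small,

$$\pi(\text{pairs that are not dense})\le\varepsilon(P+K)+P_{\ell_0}.\tag{20}$$

Radii $r<\ell_0$ contribute at most $P_{\ell_0}$. Let $R=1/\mathcal Mw(x)$ and $0<\beta<1$. By (7),

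$$\int_0^{\beta R}r^{-\alpha-1}m(x,r)\,dr\le C\beta^{d-\alpha}R^{-\alpha}m(x,R)\le C\beta^{d-\alpha}(|\cdot|^{-\alpha}*\rho)(x).$$

The radii $r\ge\beta R$ with $m(x,r)<\eta r^s$ contribute at most $\eta\beta^{-2}\mathcal Mw(x)^2$. Integrate against $\rho$, and choose $\beta$ and then $\eta$ small. This proves (20).

Fix a compact $J\subset I$. Take $\ell_1$ so small that $|z|^{\alpha+1}|\nabla(V-|z|^{-\alpha})|\le\varepsilon$ for $|z|<\ell_1$. Take $\ell_0$ so small that $P_{\ell_0}\le\varepsilon$ on $J$. Apply Proposition 4, and put

$$Y=X-x,\qquad\mathcal A=\int X\cdot j,\qquad\Sigma=1+K+P.$$

By (5) and (ii), $\mathcal A'\le\mathcal V+\varepsilon K+\iint(Y(x)-Y(y))\cdot\nabla V\,\rho\rho$. We show that

$$\mathcal A'\le\mathcal V+\nu P_{\ell_1}+C\varepsilon\Sigma,\qquad C=C(d,V).\tag{21}$$

Call a function of $(x,r)$ *negligible* if it is $O(1)$ everywhere and $O(\varepsilon)$ on dense pairs. By (20), its $\pi$-integral is $O(\varepsilon\Sigma)$.

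First consider $V-|z|^{-\alpha}$. The region $|z|<\ell_1$ contributes $O(\varepsilon P)$. For $|z|\ge\ell_1$, write $|z|^{-\alpha}=\alpha\int_{|z|}^\infty r^{-\alpha-1}dr$. The contribution is then at most $C\int_{r\ge\ell_1}\sup_{B(x,r)}|DY|\,d\pi$. The integrand is negligible by (i) and (iii).

For $|z|^{-\alpha}$ itself, take a nonzero radially nonincreasing $\varphi\in C_c^\infty(B(0,\frac12))$. Then $W=\varphi*\varphi$ is radially nonincreasing. So $\nabla W(\xi)=-\xi g(\xi)$, with $g\ge0$ smooth, radial and supported in the unit ball. Normalize $\varphi$ so that $|z|^{-\alpha}=\int_0^\infty r^{-\alpha-1}g(z/r)\,dr$. The contribution of $|z|^{-\alpha}$ is

$$\int_0^\infty r^{-\alpha-1}\iint\frac{Y(x)-Y(y)}r\cdot\nabla g(\xi)\,\rho\rho\,dr,\qquad\xi=z/r .$$

With a negligible error, replace $(Y(x)-Y(y))/r$ by $-\Gamma(x)\xi$. We have

$$-\Gamma\xi\cdot\nabla g=g\operatorname{tr}\Gamma+\Gamma:D^2W,$$

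$$D^2W(\xi)=-r^{-d}\int\nabla\varphi\Big(\frac{x-c}r\Big)\otimes\nabla\varphi\Big(\frac{y-c}r\Big)dc .$$

By (iii), the term $g\operatorname{tr}\Gamma$ contributes at most $\nu P_{\ell_1}+C\varepsilon\Sigma$. In the other term, replace $\Gamma(x)$ by $\Gamma(c)$, again with a negligible error. After integrating in $x$ and $y$, the result is nonpositive because $\Gamma(c)\ge0$. This proves (21).

Near the origin, $2V+z\cdot\nabla V=-(s+o(1))|z|^{-\alpha}$. Energy conservation gives $K\le C(1+P)$. Since $s>\nu$, there are $c,\Sigma_0>0$, depending only on $d,V,M_0,E_0$, such that

$$\mathcal V+\nu P\le-2c\Sigma\qquad\text{whenever }\Sigma\ge\Sigma_0 .$$

Choose $\varepsilon$ with $C\varepsilon\le\min(c,\mathcal V_0/(4\Sigma_0))$. Choose $\ell_1$ so small that, in addition, $P_{\ell_1}\le\mathcal V_0/4$ whenever $\Sigma\le\Sigma_0$. Then (21) gives $\mathcal A'\le-c\Sigma$ when $\Sigma\ge\Sigma_0$, and $\mathcal A'\le-\mathcal V_0/2$ otherwise.

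Since $\mathcal A^2\le4C_*^2M_0K$, we conclude that $\mathcal A'\le-c'(1+\mathcal A^2)$, with $c'>0$ independent of $u$ and $J$. So $\arctan\mathcal A$ decreases at rate at least $c'$, and $|J|\le4/c'$. This proves Theorem 2(b). ∎

### The power nonlinearity

Take $s=2s_c=d-\frac4{p-1}$. Let $U$ be the Hardy–Littlewood maximal function of $|\nabla u|$. For a.e. $x$ and all $r>0$, the Poincaré inequality gives

$$|u(x)|\le C_2\big(r^{-d/2}m(x,r)^{1/2}+rU(x)\big).$$

Where $u\ne0$, define $r(x)$ by $|u(x)|=2C_2\eta^{1/2}r(x)^{-2/(p-1)}$. If $m(x,r(x))<\eta r(x)^s$, then $|u(x)|\le2C_2r(x)U(x)$, and hence $|u|^{p+1}\le C\eta^{(p-1)/2}U^2$ at $x$. For $\eta=\eta(\varepsilon)$ small, these points contribute at most $\varepsilon K$ to $P$.

Now let $P_\ell=\int_{r(x)<\ell}|u|^{p+1}$. For fixed $\eta$, Sobolev embedding shows that $P_\ell\to0$ as $\ell\to0$, uniformly on bounded sets of $H^1$. Choose $\ell_0$ with $P_{\ell_0}\le\varepsilon$ on $J$. Proposition 4 and (5) give

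$$\mathcal A'\le\mathcal V+c_p\nu P_{\ell_1}+C\varepsilon(1+K+P).$$

Also $\mathcal V+c_p\nu P=8E-c_p(s-\nu)P$. The last two paragraphs of the preceding proof now apply, and prove Theorem 3. ∎

## 6. Proof of Theorem 2(a)

We may assume $0\in I$. In this section, constants depend only on $d$, $M$ and $\sup|x|^3|\nabla V|$. Put

$$\phi(x)=(1-|x|^{-3})_+,\qquad\omega(x,y)=\frac{\phi(x)\phi(y)}{\phi(x)+\phi(y)},\qquad\xi(x,y)=\omega^{15}|z|^{-5/2},$$

with $\omega=0$ if $\phi(x)\phi(y)=0$. The function $\phi$ is $3$-Lipschitz and radially nondecreasing. We have $\omega\le\min(\phi(x),\phi(y))$. From $1/\omega=1/\phi(x)+1/\phi(y)$ we get $|D^i(\omega^{15})|\le C\omega^{15-i}$ for $i\le4$. Let

$$\mathcal D=\int\phi^{13}|\nabla u|^2,\qquad\mathcal Z=\iint\xi\,\rho\rho<\infty,\qquad M_{\rm ext}=\int_{|x|>1}\rho .$$

If $|z|<\phi(x)/6$, then $\omega\ge\phi(x)/3$. Therefore, for all $x\ne y$,

$$\phi(x)^{12}|x-y|^{-2}\le C\big(1+\xi(x,y)^{4/5}\big).\tag{22}$$

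**The one-body term.** Define a radial function $a$ by $a(0)=0$ and $\nabla a=(1-\phi^{13})x$. It is bounded, together with its first four derivatives. It satisfies $a\ge\frac12$ for $|x|\ge1$, $|\nabla a|^2\le Ca$, and

$$\phi^{13}\,\mathrm{Id}\le\mathrm{Id}-D^2a\le C\phi^{12}\,\mathrm{Id}.$$

On a segment, $\phi$ is largest at an endpoint. So (5), (1) and (22) show that $F_1=\int a\rho$ satisfies

$$F_1''\le8E-4\mathcal D+C(1+\mathcal Z^{4/5}).\tag{23}$$

**The two-body term.** Let $k$ be even, compactly supported, smooth away from $0$, and equal to $|z|^{3/2}$ for $|z|\le1$. Put $b(x,y)=\omega^{15}k(x-y)$ and $F_2=\iint b\,\rho\rho$. The virial identity for $\Psi=u\otimes u$ on $\mathbb R^{2d}$ is

$$F_2''=4\iint D^2b(\nabla\Psi,\nabla\bar\Psi)-\iint(\Delta^2b)\rho\rho+2\iiint\mathcal T\,\rho(x)\rho(x')\rho(y),$$

where $\mathcal T=(\nabla_xb(x,y)-\nabla_xb(x',y))\cdot\nabla V(x-x')$. To justify it, replace $|z|^{3/2}$ by $(|z|^2+\epsilon^2)^{3/4}$ and use dominated convergence. Hardy's inequality and the bounds below provide the majorants.

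Since $D^2k\ge-C$, we have $D^2b\ge-C\omega^{13}$. So the first term is at least $-C\mathcal D$.

For $d\ge3$ we have $-\Delta^2|z|^{3/2}=\frac34(d-\frac12)(d-\frac52)|z|^{-5/2}>0$. Hence

$$-\Delta^2b\ge2c\,\xi-C\big(\omega^{14}|z|^{-3/2}+\omega^{13}|z|^{-1/2}+1\big)\ge2c\,\xi-C(\xi^{3/5}+\xi^{1/5}+1)\ge c\,\xi-C' .$$

In the third term, by symmetry, assume $|x'|\le|x|$. We have $|D_x^2b|\le C(\omega^{13}+\omega^{15}|z|^{-1/2})$, and $\omega(\cdot,y)\le\omega(x,y)$ on the segment $[x,x']$. By the reverse triangle inequality,

$$\int_0^1|x+\tau(x'-x)-y|^{-1/2}d\tau\le C|x-y|^{-1/2}.$$

With (22), these facts give

$$|\mathcal T|\le C\big(1+\xi(x,y)^{1/5}\big)\frac{\phi(x)^{12}}{|x-x'|^2}\le C\big(1+\xi(x,y)^{1/5}\big)\big(1+\xi(x,x')^{4/5}\big).$$

The product $\xi(x,y)^{1/5}\xi(x,x')^{4/5}$ vanishes unless all three points lie outside the unit ball. By Hölder, its integral is at most $M_{\rm ext}\mathcal Z$. Altogether,

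$$F_2''\ge(c-CM_{\rm ext})\mathcal Z-C\mathcal D-C(1+\mathcal Z^{4/5}).\tag{24}$$

**The bootstrap.** Let $F=F_1-\beta F_2$, with $\beta>0$ a small constant. Note that $|F_2|\le CM_{\rm ext}\le2CF_1$ and $|F_2'|\le C\int_{|x|>1}|j|$. Therefore

$$\tfrac14M_{\rm ext}\le F\le2F_1,\qquad|F'|^2\le CF_1K .$$

By (23), (24) and Young's inequality, there are $m_0,C_3>0$ such that $F''\le8E+C_3$ as long as $M_{\rm ext}\le m_0$.

Apply this to $u_R=R^{d/2}u(R^2t,Rx)$. It solves (3) with potential $R^2V(R\,\cdot)$, and has mass $M$ and energy $R^2E$. All constants above are unchanged. By dominated convergence, $F_1(0)=\int a(x/R)|u(0,x)|^2dx\to0$ as $R\to\infty$. So $F(0)=o(1)$ and $F'(0)=o(R)$.

For large $R$, on any interval containing $0$ on which $M_{\rm ext}\le m_0$, we obtain

$$\tfrac14M_{\rm ext}(t)\le F(0)+tF'(0)-2|E|R^2t^2\le F(0)+\frac{F'(0)^2}{8|E|R^2}\le\frac{m_0}8 .$$

By continuity, this holds on the whole interval of existence. The quadratic polynomial is negative for large $|t|$, so that interval is bounded. ∎

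## 7. Proof of Theorem 1

We use two published results.

*Quantum de Finetti theorem* [HM, LNR]. A consistent family of bosonic density matrices has the form $\gamma^{(k)}=\int|\varphi^{\otimes k}\rangle\langle\varphi^{\otimes k}|\,d\mu(\varphi)$, for a unique phase-invariant Borel probability measure $\mu$ on the unit sphere of $L^2$.

*Superposition principle in $\mathbb R^\infty$* [AT, Section 7]. Let $(\mu_t)_{t\in J}$ be a weakly continuous family of probability measures on $\mathbb R^\infty$. Let $\mathbf b$ be a Borel field with $\int_J\int|\mathbf b_l|\,d\mu_t\,dt<\infty$ for each $l$. Suppose the continuity equation with field $\mathbf b$ holds against smooth cylindrical functions. Then the $\mu_t$ are the time marginals of a probability measure on coordinatewise absolutely continuous integral curves of $\mathbf b$.

Let $\mu_t$ represent $\gamma(t)$. Admissibility says that $\int\|\varphi\|_{H^1}^{2k}\,d\mu_t$ is locally bounded for each $k$. Also $E_\gamma=\int E(\varphi)\,d\mu_0$. Embed $L^2$ in $\mathbb R^\infty$ by the real and imaginary parts of the Hermite coefficients. Put $g(\varphi)=(V*|\varphi|^2)\varphi$, and let $\mathbf b(\varphi)=i(\Delta\varphi+g(\varphi))$ on $H^1$ and $\mathbf b=0$ elsewhere. Then $\|\mathbf b(\varphi)\|_{H^{-1}}\le C(1+\|\varphi\|_{H^1}^3)$.

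Let $\Phi$ be a monomial in the Hermite coefficients and their conjugates. If its two degrees are equal, then (2) states that

$$\frac d{dt}\int\Phi\,d\mu_t=\int d\Phi[\mathbf b]\,d\mu_t.$$

If they differ, both sides vanish by phase invariance. The coordinates are bounded, so $C^1$ approximation by polynomials gives weak continuity and the continuity equation.

Fix a compact $J$ with $0\in J\subset I$. By the superposition principle and Fubini's theorem, $\mu_0$-almost every $\varphi$ is the initial value of a weak solution $u$ of (3) with $u\in L^a(J;H^1)$ for all $a<\infty$. Such a solution satisfies Duhamel's formula in $H^{-1}$. We check that it is the strong solution $\tilde u$ with the same data.

Let $r=\frac{4d}{2d-\alpha}$, $q=\frac8\alpha$ and $a=\frac8{4-\alpha}$. The pair $(q,r)$ is Strichartz admissible, and $H^1\subset L^r$. The Hardy–Littlewood–Sobolev inequality gives

$$\|g(u)-g(\tilde u)\|_{L^{q'}L^{r'}}\le C\big(\|u\|_{L^aL^r}^2+\|\tilde u\|_{L^aL^r}^2\big)\|u-\tilde u\|_{L^qL^r}.$$

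Strichartz estimates on short intervals show that $u=\tilde u$ as long as $\tilde u$ exists.

The usual contraction argument with the same trilinear estimate gives a local existence time of at least $c\|\tilde u(t)\|_{H^1}^{-a}$. Blowup at a time $t_*\in J$ would thus force $\|u(t)\|_{H^1}^a\ge c/|t_*-t|$, which is not integrable. So $\tilde u$ exists on all of $J$.

Exhausting $I$, we find that for $\mu_0$-almost every $\varphi$ the strong solution exists on $I$. The set $\{E(\varphi)\le E_\gamma\}$ has positive measure, so it contains such a $\varphi$. Apply Theorem 2 to it, with $M_0=1$, $E_0=0$ and $\mathcal V_0=8|E_\gamma|$ when $\alpha>2$. ∎

The proof shows more: $I$ is bounded as soon as $\mu_0$ gives positive mass to $\{E<0\}$, even if $E_\gamma>0$.
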